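\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\g}{\mathbf g}
\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\vr}{\varrho}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Multi-black holes saturating the AdS energy bound]{Multi-black holes of arbitrary total charge saturating the positive energy bound in four-dimensional AdS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of the four-dimensional Einstein--Maxwell equations with negative cosmological constant which contain any number of extremal black holes, are asymptotically anti--de Sitter, and attain equality in the BPS bound $E\ge J+Q$. They are AdS counterparts of the Majumdar--Papapetrou spacetimes, with the black holes in rigid rotation. Each horizon is small, but the construction is uniform in their number, so every value of the total charge occurs. For small charges and arbitrary positions in a plane, we obtain complete initial data sets with cylindrical ends which realize the equality case of the positive energy theorem with charge.
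\end{abstract}

\maketitle

\section{Introduction}

Without a cosmological constant, the positive energy theorem for the Einstein--Maxwell equations reads $m\ge|Q|$ \cite{GH}. Its equality case contains the Majumdar--Papapetrou spacetimes, in which any number of extremal black holes rest at arbitrary positions \cite{HH}. The corresponding rigidity statements are studied in \cite{CRT,HZ,Ra2}.

For a negative cosmological constant, Raulot \cite{Ra1} proved the positivity of a charged energy--momentum for spin initial data with an electric field. He left the equality case open, noting that the Reissner--Nordstr\"om--AdS solution with $m=|Q|$ is a naked singularity. In $3+1$ dimensions, with rotation and a magnetic field included, the spinorial method leads to the BPS bound $E\ge|J|+|Q|$; see \cite{GHW,KP,WX,Ral}. Equality holds for a one-parameter family of Kerr--Newman--AdS black holes \cite{KP,CK1} and for their images under AdS isometries (cf.\ the revolving black holes of \cite{Kim}). To our knowledge, no other electrovacuum black holes with the standard asymptotics were known to attain it.

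In particular, it has been an open question whether the Majumdar--Papapetrou solutions have a counterpart in AdS. The closest work is that of Cai and Liu \cite{CL}, who state this question and propose building such solutions from charged sources boosted onto circular orbits. We follow their physical picture. The exact multi-centered solutions of \cite{ChK} are time-dependent, and the numerical binaries of \cite{BS} are held apart by an electric field imposed at infinity.

We answer the question affirmatively. Theorem~\ref{T1} produces supersymmetric spacetimes with $N$ black holes, without struts, closed causal curves or external fields. Its smallness condition does not depend on $N$, so the total charge can be arbitrarily large. Theorem~\ref{T2} gives complete initial data attaining equality, and shows that the nonlinear relation between $J$ and $Q$ obeyed by the known black holes is not a consequence of equality.

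We start from the local description of supersymmetric solutions by Caldarelli and Klemm \cite{CK2}, in the form given in \cite{CCKM}. It yields an elliptic system on the product of an interval and a hyperbolic plane, which we solve with conical singularities at prescribed points. The main difficulty is at infinity. The linearized operator sits exactly at the bottom of the spectrum of the hyperbolic plane, and the stationary Killing field becomes null on the equator of the conformal boundary. A perturbation which is small in the stationary frame could therefore be unbounded in the static frame, and could destroy causality. Both problems are resolved by a nonlinear cancellation, proved in Section~\ref{S-eq}.

Our results have the following limits. Each black hole is small. We prove only a continuous extension across the horizons; smoothness is not expected \cite{HKS}. For large total charge we construct a global time function, but we do not show that the standard slice at infinity extends to a global one. Finally, we do not classify the equality case.

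\section{Definitions and statement of the results}

\subsection{Asymptotically AdS electrovacuum spacetimes}
We consider solutions $(\g,\F)$ of
\[
\mathrm{Ric}_{\alpha\beta}-\tfrac12R_\g\,\g_{\alpha\beta}-3\g_{\alpha\beta}
=2\F_{\alpha\mu}\F_\beta{}^\mu-\tfrac12\g_{\alpha\beta}\F_{\mu\nu}\F^{\mu\nu},\qquad d\F=d{\star}\F=0 .
\]
The AdS metric is
\[
\g_0=-\cosh^2r\,dT^2+dr^2+\sinh^2r\,(d\theta^2+\sin^2\theta\,d\varphi^2).
\]
We set $X=1/\cosh r$, so that $X^2\g_0$ is the product of a line and a round hemisphere. A solution is \emph{asymptotically AdS} if it contains a region identified with $\{r>r_0\}$ in which $\g-\g_0$, $\F$ and all their $\g_0$-covariant derivatives are $O(X^2)$ in the static orthonormal frame.

It is \emph{supersymmetric} if $\F=dA$ and there is a non-zero Dirac spinor $\psi$ with
\begin{equation}\label{KSE}
\big(\nabla_\mu-iA_\mu+\tfrac12\Gamma_\mu+\tfrac i4\F_{ab}\Gamma^{ab}\Gamma_\mu\big)\psi=0 .
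\end{equation}
The spinor conventions are those of \cite{CK2}. The vector field $K^\mu=i\bar\psi\Gamma^\mu\psi$ is then Killing.

\subsection{The charged energy--momentum}
Near infinity, the slice $\{T=0\}$ has future unit normal $n$, metric $g$, second fundamental form $k=\nabla n$ and electric field $\F(\cdot,n)$. These data satisfy the decay conditions of \cite{Ra1} with $\tau=2$. The integrability condition also holds, since the stress--energy tensor is $O(X^4)$.

Let $\Xi$ be the charged energy--momentum of \cite{Ra1}, which extends that of \cite{CN,Mi}. For a Killing field $Z$ of $\g_0$ with lapse $V$ and shift $\alpha$, we write $\Xi(Z)=\Xi(V,\alpha,0)$. With $\nu$ the outer normal of the coordinate spheres $S_r$, the energy, angular momentum and charge are
\begin{gather*}
E=\Xi(\partial_T),\qquad J=-\Xi(\partial_\varphi)=-\frac1{8\pi}\lim_{r\to\infty}\oint_{S_r}k(\partial_\varphi,\nu),\\
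Q=\frac1{4\pi}\lim_{r\to\infty}\oint_{S_r}\F(\nu,n).
\end{gather*}

\subsection{Multi-black hole theorems}
For $0<q<1$ and $x\in[-1,1]$, put
\begin{gather*}
\lambda=1+6q^2+q^4,\qquad H=(1-x^2)(1-q^4x^2),\qquad S=q^2(1+q^2x^2),\\
P=H+\lambda x^2=1+6q^2x^2+q^4x^4 .
\end{gather*}
The supersymmetric Kerr--Newman--AdS black hole of horizon radius $q$ has $Q=q/(1-q^2)$ and $J=q^3/(1-q^2)^2$. Its near-horizon metric is
\begin{multline}\label{NH}
\g_q=S\Big(-\frac{\lambda\vr^2dt^2}{q^4(1+q^2)^2}+\frac{d\vr^2}{\lambda\vr^2}+\frac{dx^2}H\Big)\\
+\frac{q^4H}{(1-q^2)^2S}\Big(d\xi-\frac{2(1-q^2)}{q(1+q^2)}\vr\,dt\Big)^2,
\end{multline}
where $\vr>0$ and $(x,\xi)$ are coordinates on $\mathbb S^2$.

The orbits of $\partial_T+\partial_\varphi$ in the equatorial plane of AdS are timelike geodesics. They are labelled by $w=e^{i(T-\varphi)}\tanh r$ in the unit disc $\mathbb D$, which we equip with the metric $\gamma=|dw|^2/(1-|w|^2)^2$ of curvature $-4$.

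A finite subset of $\mathbb D$ is \emph{$\delta$-admissible} if its points are at mutual distance at least $\delta$ and lie within distance $1/\delta$ of one geodesic. Every finite set is $\delta$-admissible for some $\delta$. For each $\delta$ there are $\delta$-admissible sets of every cardinality.

\begin{theorem}\label{T1}
For each $\delta\in(0,1]$ there is $\e_0>0$ with the following property. Let $N\ge1$, let $\{w_1,\dots,w_N\}$ be $\delta$-admissible, and let $\delta\e\le q_i\le\e$ with $0<\e\le\e_0$. Then there is a smooth supersymmetric solution $(\g,\F)$ on $\R\times(\R^3\setminus\{p_1,\dots,p_N\})$ such that:
\begin{enumerate}
\item[(a)] $K$ generates the factor $\R$ and is everywhere timelike. There is a global function with timelike gradient.
\item[(b)] The solution is asymptotically AdS, and $K=\partial_T+\partial_\varphi$ in the chart at infinity.
\item[(c)] Near $p_i$, $\g-\g_{q_i}=O(\vr^{1/2})$ with all derivatives, in the coframe formed by $\vr\,dt$, $d\vr/\vr$ and a coframe of $\mathbb S^2$. The metric extends continuously across a null hypersurface $\{\vr=0\}\simeq\R\times\mathbb S^2$ generated by $K$.
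\item[(d)] $E=J+Q$, and $Q=\sum_iq_i/(1-q_i^2)$.
\end{enumerate}
\end{theorem}

Taking equal charges at equally spaced points of a geodesic, we obtain:

\begin{corollary}
For every $Q>0$ and every sufficiently large $N$, there is such a spacetime with $N$ black holes and total charge $Q$.
\end{corollary}

\begin{theorem}\label{T2}
In Theorem~\ref{T1}, fix the points $w_i$ and let $\e$ be small enough. Then $\{T=0\}$ extends to a complete spacelike hypersurface with one asymptotically AdS end and $N$ asymptotically cylindrical ends. Moreover, for every Killing field $Z$ of $\g_0$,
\begin{equation}\label{first}
\Xi(Z)=-\sum_iq_i\,\g_0(Z,\partial_T+\partial_\varphi)\big|_{w_i}+O(\e^2).
\end{equation}
In particular, $J=\sum_iq_i|w_i|^2/(1-|w_i|^2)+O(\e^2)$.
\end{theorem}

For two equal black holes at $\pm w$, the eight components of $\Xi$ other than $E$, $J$ and $Q$ are $O(\e^2)$ by \eqref{first}. The ratio $J/Q$ tends to $|w|^2/(1-|w|^2)$, which is an arbitrary positive number. By contrast, a single supersymmetric Kerr--Newman--AdS black hole at rest has $J=O(Q^3)$.

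\section{The supersymmetric equations}

\subsection{Reduction to an elliptic system}
We use the following result of \cite[\S3]{CK2}, in the form \cite[(2.1)--(2.10)]{CCKM}. Let $\hat\phi,\hat B$ be real functions of $(z,w)\in\R\times\mathbb C$. Set $\hat h=dz^2+e^{2\hat\phi}|dw|^2$ and $F=\partial_z\hat\phi+i\hat B$. Suppose that $F\ne0$ and
\begin{equation}\label{CK}
\Delta_{\hat h}\hat\phi=\tfrac32|F|^2,\qquad \Delta_{\hat h}F+F^3+(2F-\bar F)\partial_zF=0 .
\end{equation}
The real part of the second equation follows from the first. Put
\[
\mathsf j=\tfrac12\Im(\bar F\,dF)+\tfrac12|F|^2\hat B\,dz,\qquad f=\Re(2i/F),\qquad \chi=z-\Im(2i/F).
\]
Then $\star_{\hat h}\mathsf j$ is closed. If $d\omega=\star_{\hat h}\mathsf j$, then
\begin{equation}\label{ans}
\g=-\frac4{|F|^2}(dt+\omega)^2+\frac{|F|^2}4\hat h,\qquad
\F=df\wedge(dt+\omega)+\frac{|F|^2}4\star_{\hat h}d\chi
\end{equation}
solves the Einstein--Maxwell equations. It has a solution of \eqref{KSE} with $K=\partial_t$ and $\bar\psi\psi=f$, which is global on simply connected domains. By \eqref{CK}, a potential for $\F$ is
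\begin{equation}\label{pot}
A=f(dt+\omega)-\tfrac12{*}d_w\hat\phi ,
\end{equation}
where $d_w$ and $*$ are the differential and the Hodge star in the $w$-plane.

We now take $w\in\mathbb D$ and substitute
\[
z=\tan\sigma,\qquad e^{2\hat\phi}|dw|^2=\frac{e^{2u}\gamma}{\cos^4\sigma},\qquad \hat B=B\cos^2\sigma .
\]
Let $\Omega=[-\frac\pi2,\frac\pi2]\times\mathbb D$. A prime denotes $\partial_\sigma$, and $\Delta=\Delta_\gamma$. The system \eqref{CK} becomes
\begin{equation}\label{sys}
\begin{aligned}
\mathcal P_1&:=e^{-2u}(\Delta u+4)+u''+\tfrac12u'^2+2-\tfrac32B^2=0,\\
\mathcal P_2&:=e^{-2u}\Delta B+B''+3u'B'+(3u''+3u'^2+4-B^2)B=0 .
\end{aligned}
\end{equation}
With $G=\sin\sigma+\frac12(u'+iB)\cos\sigma$ and $h=d\sigma^2+e^{2u}\gamma$, we have $F=2G\cos\sigma$ and
\begin{equation}\label{metric}
\g=\frac1{\cos^2\sigma}\Big(-\frac{(dt+\omega)^2}{|G|^2}+|G|^2h\Big),\qquad f=\frac B{2|G|^2}.
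\end{equation}

We write $U=(u,b)$ with $b=B-2$. \emph{Throughout, $U$ is even in $\sigma$ and vanishes at $\sigma=\pm\pi/2$.} On these two faces $\star_{\hat h}\mathsf j$ restricts to $2\,dA_\gamma$. Choose $\omega_0$ on $\mathbb D$ with $d\omega_0=2\,dA_\gamma$, and define a one-form $\omega$ without $d\sigma$-component by
\begin{equation}\label{om}
\omega'=-2*\Im(\bar G\,d_wG),\qquad \omega=\omega_0\ \text{ at }\sigma=\pm\pi/2 .
\end{equation}
The right-hand side of this equation is odd in $\sigma$, so the integrations from the two faces agree on $\{\sigma=0\}$. Hence, if $U$ is singular only at finitely many points of $\{\sigma=0\}$, then $\omega$ is smooth away from these points. The form $d\omega-\star_{\hat h}\mathsf j$ is closed, has no $d\sigma$-component and vanishes on the faces, so it is zero. Changing $\omega_0$ only adds a function of $w$ to $t$.

We use two models of $(\mathbb D,\gamma)$. In both, $\gamma=v_0^{-2}(dy^2+d\xi^2)$, the coordinate $-y+i\xi$ is holomorphic, and $\partial_\xi$ is Killing.
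\begin{itemize}
\item \emph{Disc:} $w=e^{-y+i\xi}$, $v_0=2\sinh y$, $\omega_0=d\xi/(e^{2y}-1)$ and $R=\sqrt{1-|w|^2}$.
\item \emph{Strip:} $0<y<\pi$, $\xi\in\R$, $v_0=2\sin y$, $\omega_0=\frac12\cot y\,d\xi$ and $R=\sqrt{\sin y}$. The axis $y=\pi/2$ is the geodesic in the definition of admissibility.
\end{itemize}
We write $R_d$ and $R_s$ for the two functions $R$ when they must be distinguished.

For $U=0$ in the disc model, \eqref{metric} is $\g_0$, with $T=t$, $\varphi=t-\xi$ and $X=R\cos\sigma$. The conformal boundary consists of the two faces and of the equator $\{R=0\}$. Near the equator, $t$, $\xi$ and $\zeta=X+iY:=Re^{i\sigma}$ are smooth coordinates for $X^2\g_0$.

\subsection{The near-horizon solution}
Let $\kappa=(1-q^4)/\lambda$ and $D=1+2iqx+q^2x^2$, so that $|D|^2=P$. Define
\begin{equation}\label{cone}
\begin{gathered}
z=\vr x,\qquad w=\vr^\kappa\sqrt{\frac{1-x^2}{1-q^4x^2}}\,e^{i\xi},\\
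e^{\phi_q}=\frac{\sqrt\lambda\,\vr^{1-\kappa}(1-q^4x^2)}{1-q^4},\qquad B_q=\frac{2q(1-q^2x^2)}{\vr P}.
\end{gathered}
\end{equation}
At $q=0$ these are polar coordinates, and $\phi_0=B_0=0$.

\begin{lemma}\label{Lcone}
For small $q>0$, the pair $(\phi_q,B_q)$ solves \eqref{CK} on $\R^3\setminus\{0\}$. The corresponding solution \eqref{ans} has metric $\g_q$ and charge $q/(1-q^2)$.
\end{lemma}

\begin{proof}
From \eqref{cone} we find
\[
\hat h=P\Big(\frac{d\vr^2}\lambda+\frac{\vr^2dx^2}H\Big)+\frac{\vr^2H}{\kappa^2\lambda}d\xi^2,\qquad
\partial_z=\frac{\lambda x\vr\,\partial_\vr+H\partial_x}{P\vr}.
\]
On axisymmetric functions, $P\vr^2\Delta_{\hat h}=\lambda\,\partial_\vr\vr^2\partial_\vr+\partial_xH\partial_x$. It follows that $F=\Phi/\vr$ with $\Phi=D_x/D$, and that $\Delta_{\hat h}\phi_q=6S/(P\vr^2)=\frac32|F|^2$.

Since $H=P-\lambda x^2$, the left-hand side of the second equation in \eqref{CK}, multiplied by $P\vr^3$, is
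\[
P\,(\Phi_{xx}+3\Phi\Phi_x+\Phi^3)-\lambda x\big[(x\Phi)_{xx}+(2\Phi-\bar\Phi)(x\Phi)_x\big].
\]
The first term is $PD_{xxx}/D=0$. The second vanishes because $(x\Phi)_x=2iq\bar D/D^2$.

The equation for $\omega$ is solved by
\[
\omega_q=\frac{2q^3H}{(1-q^4)P\vr}\,d\xi,
\]
and substitution in \eqref{ans} gives \eqref{NH}. The flux of $\star\F$ through a sphere equals that of $\frac14|F|^2df+\chi\mathsf j$. The $d\vr$-component of this form is $B_q|1-x\Phi|^2/(2\vr)$. The charge is therefore
\[
\frac q{2\kappa}\int_{-1}^1\frac{(1-q^2x^2)^3}{P^2}\,dx=\frac q{2\kappa}\Big[\frac{x(1+q^2x^2)}P\Big]_{-1}^1=\frac q{1-q^2}.\qedhere
\]
\end{proof}

\subsection{The linearized operator}
The linearization of \eqref{sys} at $U=0$ is
\[
LU=\big(\Delta u+u''-8u-6b,\ \ \Delta b+b''-8b+6u''\big).
\]
Its principal part is triangular with Laplacians on the diagonal, so the Dirichlet problem is elliptic. Let $R_i=1/\cosh d_\gamma(\cdot,w_i)$, and put
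\[
\cR=\sum_iR_i,\qquad \cS=\sum_iR_i^{3/2}.
\]
Admissibility gives $R_i\le CR_se^{-|\xi-\xi_i|/2}$ in the strip, with a bounded number of points $w_i$ per unit of $\xi$. Hence $\sum R_i^{1/2}\le C$. Using the Cauchy--Schwarz inequality for the second estimate, we get
\begin{equation}\label{wts}
\cR\le CR_s,\qquad \cR^2\le C\cS,
\end{equation}
with $C$ depending only on $\delta$. Also $\cR\le CR_d$, with $C$ depending on the points. We fix $\alpha\in(0,1)$ and use the uniformly local H\"older norms of $d\sigma^2+\gamma$.

\begin{lemma}\label{Llin}
Let $(W_1,W_2)$ be $(\cR,\cS)$, $(R_d,R_d^{3/2})$ or $(R_s,R_s^{3/2})$. For even $\mathbf h\in W_2C^{0,\alpha}$, the equation $LU=\mathbf h$ has a unique solution $U\in W_1C^{2,\alpha}$. It satisfies $\|U\|\le C\|\mathbf h\|$ with a universal constant $C$.
\end{lemma}

\begin{proof}
Expand in the functions $\cos m\sigma$, with $m$ odd and positive. For $Z_m^\pm=u_m\pm b_m/m$, the system decouples:
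\begin{equation}\label{modes}
\big(\Delta+1-(m\pm3)^2\big)Z_m^\pm=h_{1,m}\pm h_{2,m}/m .
\end{equation}
For $Z_3^-$ this operator is at the bottom of the spectrum of $-\Delta$. A direct computation gives
\[
(\Delta+1)R^s=\big((s-1)^2-s^2R^p\big)R^s,
\]
with $p=2$ for $R_d$ and $R_i$, and $p=4$ for $R_s$. Thus $9R-4R^{3/2}$ lies between $5R$ and $9R$, and
\[
(\Delta+1-j^2)(9R-4R^{3/2})\le-(1+5j^2)R^{3/2}.
\]
We use this function, or its sum over $i$, as a barrier. Solving on an exhaustion by discs gives $|Z_m^\pm|\le Cm^{-2}\|\mathbf h\|W_1$. Hence $|u_m|+|b_m|\le Cm^{-1}\|\mathbf h\|W_1$, which bounds $U(\cdot,w)$ in $L^2(d\sigma)$. Local elliptic estimates, applied alternately to the two equations, give the $C^{2,\alpha}$ bound.

For uniqueness, note that $W_1=O(R_s)$ in all three cases. The positive function $R_s\big(2-\log R_s+\cosh(\xi/2)\big)$ is a supersolution of $\Delta+1$, and its ratio to $R_s$ tends to $+\infty$ at infinity. By the maximum principle, a homogeneous solution of \eqref{modes} which is $O(R_s)$ vanishes.
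\end{proof}

\section{Proof of the main results}

Constants depend only on $\delta$, except in the disc model, where they may also depend on the points $w_i$. They never depend on $\e$.

\subsection{Solving the equations}
Choose disjoint balls $\mathcal U_i$ of equal small radius about $p_i=(0,w_i)$. On $\mathcal U_i$ we use a disc coordinate $w$ centered at $w_i$, and write $\mathbf x=(\sigma,w)$. Let $\ell$ be equal to $1$ outside these balls. On $\mathcal U_i$, let it be a non-decreasing function of $|\mathbf x|$, smooth and positive away from $p_i$, and proportional to $|\mathbf x|$ near $p_i$. Let $\eta_i$ be a radial cut-off in $\mathcal U_i$, equal to $1$ near $p_i$.

With the H\"older norms of $\ell^{-2}(d\sigma^2+\gamma)$, define
\[
\mathcal X=\ell^{1/2}\cR\,C^{2,\alpha}\times\ell^{-1/2}\cR\,C^{2,\alpha},\qquad
\mathcal Y=\ell^{-3/2}\cS\,C^{0,\alpha}\times\ell^{-5/2}\cS\,C^{0,\alpha}.
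\]
We give $\R^N$ the supremum norm.

\begin{lemma}\label{Linv}
There is a linear map $\mathcal Y\to\R^N\times\mathcal X$, $\mathbf h\mapsto(c,u_*,b_*)$, of norm at most $C$, such that $L(\sum c_i\eta_i+u_*,b_*)=\mathbf h$ away from the points $p_i$.
\end{lemma}

\begin{proof}
On a Euclidean ball of radius $a$, the Newton potential of a source $O(|\mathbf x|^{-3/2})$ is a constant plus $O(|\mathbf x|^{1/2})$. That of a source $O(|\mathbf x|^{-5/2})$ is $O(|\mathbf x|^{-1/2})$. Weighted Schauder estimates hold in both cases.

In these norms, $L$ differs from the Euclidean Laplacian acting on each component by an operator of norm $O(a)$. A Neumann series therefore solves $LU=\mathbf h$ near each $p_i$. After cutting off these local solutions, the remaining source vanishes near the $p_i$, and Lemma~\ref{Llin} applies to it. Finally, a $C^{2,\alpha}$ function near $p_i$ is a constant plus $O(\ell)$.
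\end{proof}

The cone \eqref{cone} scales anisotropically, so we change coordinates in a way that depends on $q=(q_1,\dots,q_N)$. Let $\Phi_q(\sigma,w)=(\sigma,\ell^{\kappa_i-1}w)$ on $\mathcal U_i$, where $\kappa_i=\kappa(q_i)$, and let $\Phi_q$ be the identity elsewhere. For small $q$, this is a diffeomorphism of $\Omega\setminus\{p_i\}$. We transport $\ell$, $\eta_i$ and $\mathcal X$ by $\Phi_q$. Then $\ell$ is comparable to $\vr$ near $p_i$. We look for a solution of the form
\begin{equation}\label{form}
\begin{aligned}
u&=\sum_i\eta_i\big(\phi_{q_i}(\sigma,e^{c_i}w)+c_i\big)+u_*,\\
b&=\sum_i\eta_iB_{q_i}(\sigma,e^{c_i}w)+b_* .
\end{aligned}
\end{equation}

\begin{proposition}\label{Psol}
For $\e\le\e_0(\delta)$, the system \eqref{sys} has a solution \eqref{form} which is smooth on $\Omega\setminus\{p_i\}$ and depends smoothly on $q$. It satisfies $|c|+\|(u_*,b_*)\|_{\mathcal X}\le C\e$, and the same bound holds for all higher derivatives. Moreover $B>0$.
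\end{proposition}

\begin{proof}
For $\mathbf h\in\mathcal Y$, take $(c,u_*,b_*)$ from Lemma~\ref{Linv}. Let $\mathcal P(q,\mathbf h)$ be the pull-back by $\Phi_q$ of $(\mathcal P_1,\mathcal P_2)$ evaluated on \eqref{form}. We claim that $\mathcal P$ is a smooth map from a neighborhood of $0$ in $\R^N\times\mathcal Y$ to $\mathcal Y$, with bounds independent of $N$.

Outside the balls, $\mathcal P$ equals $\mathbf h$ plus terms at least quadratic in $(u_*,b_*)$. These terms belong to $\mathcal Y$ by \eqref{wts}.

Near $p_i$, the fields $\ell\partial_\sigma$ and $\ell^{\kappa_i}\partial_w$ pull back to combinations of the $\ell\partial_{\mathbf x}$. The coefficients depend only on $\mathbf x/|\mathbf x|$ and are smooth in $q_i$. The functions $\phi_{q_i}-(1-\kappa_i)\log\ell$ and $\ell B_{q_i}$ also depend only on $\mathbf x/|\mathbf x|$, and smoothly on $(q_i,c_i)$. Now $\ell^2\mathcal P_1$ and $\ell^3\mathcal P_2$ are polynomials in $\ell^{2-2\kappa_i}e^{-2u}$, in $\ell B$, and in the derivatives of $u$ and $\ell B$ along the fields above. Their scale-invariant part is \eqref{CK} for the cone, with $z=\sigma$ and $w$ rescaled, and it vanishes by Lemma~\ref{Lcone}. Every other term contains a factor $u_*$, $\ell b_*$, or a power $\ell^s$ with $s>3/4$. Such terms are $O(\ell^{1/2})$, also after differentiation in the parameters. This proves the claim.

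At $q=0$, the map $\Phi_q$ is the identity and \eqref{form} reduces to $(\sum c_i\eta_i+u_*,b_*)$. Hence $\mathcal P(0,0)=0$ and $\partial_{\mathbf h}\mathcal P(0,0)=\mathrm{Id}$. The implicit function theorem gives $\mathbf h(q)=O(\e)$ on a ball of radius independent of $N$. Higher derivatives are controlled by Schauder estimates.

Finally, $B_{q_i}=2q_i\vr^{-1}(1+O(\e^2))$ and $|b_*|\le C\e\ell^{-1/2}\le C\e^{1/2}(1+\e/\ell)$. Therefore, for some $c_0>0$ and as $\e\to0$,
\begin{equation}\label{Bpos}
B\ge(2-o(1))(1+c_0\e/\ell).\qedhere
\end{equation}
\end{proof}

Since $B>0$, the function $G$ has no zero. Thus \eqref{pot}, \eqref{metric} and \eqref{om} define a supersymmetric solution on $\R\times(\operatorname{int}\Omega\setminus\{p_i\})$, on which $K=\partial_t$ is timelike.

\subsection{The behavior near the equator}\label{S-eq}
We work in either model, in a region $\{y<y_0\}$ disjoint from the balls $\mathcal U_i$. The side $y\to\pi$ of the strip is treated in the same way. Let $\mathsf D=2y\partial_y$. We write $\cO(R^s)$ for a function which is $O(R^s)$ together with all its derivatives along $\mathsf D$, $\partial_\sigma$ and $\partial_\xi$. Put
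\[
v=v_0e^{-u},\qquad \beta=B-v_y,\qquad \mu=|G|^2/v-\omega_\xi .
\]
For AdS these quantities are $v_0$, $\beta_0=\cO(R^4)$ and $\mu_0$. Here $\mu_0=1/(1+e^y)$ in the disc and $\mu_0=\frac12\tan(y/2)$ in the strip.

The two terms defining $\mu$ are of size $R^{-2}$, and each is perturbed at order $R^{-1}$. The next proposition shows that three orders cancel in their difference.

\begin{proposition}\label{Peq}
There is a function $a(\xi)=\cO(\e)$ such that
\begin{gather}
u=aR\cos3\sigma+\cO(\e R^2),\qquad b=-3u+\cO(\e R^2),\label{lead}\\
\beta-\beta_0=\cO(\e R^3),\qquad \omega_y=\cO(\e R),\qquad \mu-\mu_0=\cO(\e R^2).\label{cancel}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: tangential regularity.} Proposition~\ref{Psol} and \eqref{wts} give $U=O(\e R)$ with all derivatives along $\mathsf D$, $\partial_\sigma$ and $y\partial_\xi$. A difference quotient $\dot U$ of $U$ in $\xi$ satisfies $L\dot U=\mathcal B\dot U$, where $\mathcal B$ is a second-order operator with coefficients $O(\e R)$.

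Cut $\dot U$ off in $y$ and apply Lemma~\ref{Llin} with the weights $(R,R^{3/2})$. This gives
\[
\|\dot U\|\le C\e y_0^{1/4}\|\dot U\|+C\e ,
\]
where the last term comes from the region $y\simeq y_0$. For small $y_0$ we conclude that $\partial_\xi U=O(\e R)$. Higher $\xi$-derivatives satisfy the same equation with sources $O(\e R^2)$. By induction, $U=\cO(\e R)$.

\emph{Step 2: the leading term.} We use a standard fact about the two constant-coefficient Dirichlet problems in $(\log y,\sigma)$ which appear below. Their homogeneous solutions have odd integer exponents in $R$. Suppose that a solution is $\cO(R^{s_0})$ and its source is $\cO(R^s)$, where $s>s_0$ is not an odd integer. Then it is a sum of homogeneous solutions with exponents in $[s_0,s)$, plus $\cO(R^s)$. This follows by expanding in $\cos m\sigma$, integrating the resulting ordinary differential equations and applying Schauder estimates, with $\xi$ as a parameter.

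By Step 1, replacing $\Delta$ by $\mathsf D^2-2\mathsf D$ in $LU=\cO(\e R^2)$ does not change the order of the source. By \eqref{modes}, the exponents are $1\pm|m\pm3|$. The only one in $[1,2)$ is the double root $1$ for $Z_3^-$, and its logarithmic solution is excluded by $U=O(R)$. This proves \eqref{lead}. It also shows that
\[
\beta-\beta_0=b+2u+\mathsf Du+\cO(\e R^2)=\cO(\e R^2).
\]

\emph{Step 3: an equation for $\beta$.} Let $\mathcal N=vv_{yy}+\frac12v_y^2-u''-\frac12u'^2-2$. The equation $\mathcal P_1=0$ reads
\begin{equation}\label{N}
\mathcal N=-3v_y\beta-\tfrac32\beta^2+v^2u_{\xi\xi}.
\end{equation}
Using $v'=-u'v$, one checks the identity
\begin{multline*}
\mathcal P_2=v\mathcal N_y-2v_y\mathcal N+v^2\beta_{yy}+\beta''+3u'\beta'\\
+(3u''+3u'^2+4)\beta-(B^3-v_y^3)+v^2B_{\xi\xi}.
\end{multline*}
We insert \eqref{N}, use $v=2y(1+\cO(R))$, and subtract the same equation for AdS. For $\tilde\beta=\beta-\beta_0$, which vanishes on the faces, this gives
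\[
\big((\mathsf D-4)^2+\partial_\sigma^2\big)\tilde\beta=\mathcal B_1\tilde\beta+\cO(\e R^5).
\]
Here $\mathcal B_1$ is a differential operator in $\mathsf D$ and $\partial_\sigma$ with coefficients $\cO(R)$. The exponents are now $4\pm m$. Applying the fact of Step 2 successively with $s=\frac52$, $\frac72$ and $4$, we obtain
\begin{equation}\label{beta}
\tilde\beta=a_1(\xi)R^3\cos\sigma+\cO(\e R^4),\qquad a_1=\cO(\e).
\end{equation}

\emph{Step 4: the cancellation.} Equation \eqref{om} says that
\[
\omega_\xi'=2\Im(\bar GG_y),\qquad \omega_y'=-2\Im(\bar GG_\xi).
\]
The second relation gives $\omega_y=\cO(\e R)$. For the first, write $G=G_1+iG_2$. Differentiation yields
\[
\frac{v\mu'}{\cos\sigma}=G_1\big(2+u''+\tfrac12u'^2-\tfrac12B^2-vB_y\big)+G_2\big(B'+u'B+vu'_y\big).
\]
By \eqref{N} and $v'=-u'v$, the right-hand side equals
\[
G_1\big((B+v_y)\beta-v\beta_y-v^2u_{\xi\xi}\big)+G_2(\beta'+u'\beta).
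\]
This expression vanishes for AdS. By \eqref{beta}, it is therefore
\[
\sin\sigma\,(4-\mathsf D)\tilde\beta+\cos\sigma\,\tilde\beta'+\cO(\e R^4).
\]
The contributions of $R^3\cos\sigma$ to the first two terms cancel. Hence $\mu'=\cO(\e R^2)$. Since $\mu=\mu_0$ on the faces, \eqref{cancel} follows.
\end{proof}

\subsection{The time function: proof of Theorem~\ref{T1}(a)}\label{S-time}
We use the form $\omega_0$ of the strip, so all constants are independent of $N$. By \eqref{metric}, $dt$ is timelike exactly where $|\omega|_h<|G|^2$.

For $y<y_0$ we have $\mu_0\ge R^2/C$. Proposition~\ref{Peq} then gives, for small $\e$,
\[
|G|^4-|\omega|_h^2=v\mu\,(2|G|^2-v\mu)-v^2\omega_y^2\ge R^4/C-C\e^2R^6>0 .
\]
The same holds for $y>\pi-y_0$.

In the remaining band, $|\omega_0|_\gamma\le\cos y_0<1$. Write $\kappa=\kappa_i$ on $\mathcal U_i$, and recall that $\ell=1$ elsewhere. By \eqref{cone} and \eqref{form},
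\[
|u'|\le C(\e^2\ell^{-1}+\e\ell^{-1/2}),\qquad e^{-u}\le(1+o(1))\ell^{\kappa-1}.
\]
Together with \eqref{Bpos}, and after decreasing $c_0$, this gives
\[
|G|^2\ge(1-o(1))(1+c_0\e/\ell)^2 .
\]
Each derivative in $w$ costs a factor $\ell^{-\kappa}$, so \eqref{om} gives
\[
|\omega'|_\gamma\le C\ell^{-\kappa}(\e^2\ell^{-1}+\e\ell^{-1/2})(1+\e/\ell).
\]
Integrating from the nearer face, we find
\[
|\omega-\omega_0|_\gamma\le C\e^{1/2}\ell^{1-\kappa}(1+\e/\ell)^2 .
\]
Finally, $1-\kappa\le6\e^2$. Considering $\ell\ge\e^2$ and $\ell\le\e^2$ separately shows that $\ell^{\kappa-1}\le(1+o(1))(1+c_0\e/\ell)$. Hence $|\omega|_h\le(\cos y_0+o(1))|G|^2$ in the band, and $t$ has timelike gradient everywhere. \qed

\subsection{The chart at infinity: proof of Theorem~\ref{T1}(b)}\label{S-chart}
We now use the disc model. Near the equator, tensors are estimated through their components in the coordinates $(t,\xi,X,Y)$. Put
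\[
\vartheta=dt+\omega_y\,dy-\mu\,d\xi,\qquad \Theta=i\bar G\,(v^{-1/2}dy+iv^{1/2}d\sigma).
\]
Since $v_0=e^yR^2$, formula \eqref{metric} can be written as
\[
e^{y-u}X^2\g=-2\vartheta\,d\xi-v|G|^{-2}\vartheta^2+|\Theta|^2 .
\]
By \eqref{cancel}, the first two terms differ from their AdS values by $\cO(\e R^2)$. The AdS value of $\Theta$ is $\Theta_0=d\zeta+\cO(R^2)$. By \eqref{lead},
\[
\Theta-\Theta_0=-\tfrac34aR(e^{3i\sigma}+e^{i\sigma})\,d\zeta+\tfrac14aR(e^{5i\sigma}+e^{-i\sigma})\,d\bar\zeta+\cO(\e R^2).
\]
The right-hand side is $d\zeta_1+\cO(\e R^2)$, where
\[
\zeta_1=-\tfrac18a\,\big(2\zeta^3/\bar\zeta+3\zeta^2-\bar\zeta^2\big).
\]
This function vanishes on the faces, and $\Re\zeta_1=-\frac12aXR\cos3\sigma$. Thus $(X+\Re\zeta_1)^2=e^{-u}X^2(1+\cO(\e R^2))$.

We replace $\zeta$ by $\zeta+\zeta_1$ as a coordinate, with a cut-off in $R$. In the new coordinates,
\[
\mathsf k:=X^2(\g-\g_0)=\cO(\e R^2).
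\]
The tensor $\mathsf k$ is smooth up to the faces. Its tangential part vanishes there, because $u=0$, $|G|=1$ and $\omega=\omega_0$ on the faces.

The potential \eqref{pot} is also smooth up to the faces. Near the equator it equals, up to a closed form,
\[
f\vartheta+\frac\beta{2v}\,d\xi-\tfrac12u_\xi\,dy .
\]
This differs from its AdS value by $\cO(\e R)$. So the components of $\F$ are $\cO(\e)$, which means that $\F=O(\e X^2)$ in the static frame.

It remains to make $\mathsf k$ vanish to second order on the faces. There $\mathrm{Ric}+3\g=O(X^4)$. By \cite[Ch.~4]{FG}, the geodesic normal form of $\g$ relative to the given boundary metric agrees with that of $\g_0$ up to relative order $X^2$. Only the two-jet in $X$ of the resulting change of coordinates matters. In boundary coordinates $x^j$ it has the form
\[
(X,x^j)\longmapsto\big(X+a_0X^2,\ x^j+a_1^jX+a_2^jX^2\big).
\]
The coefficients $a_1^j$ are smooth functions of $\mathsf k|_{X=0}$. The coefficients $a_0$ and $a_2^j$ are smooth functions of the one-jet of $\mathsf k$. All of them vanish when $\mathsf k$ does, and they are $K$-invariant. Hence $a_1^j=\cO(\e Y^2)$ and $a_0,a_2^j=\cO(\e|Y|)$.

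We apply this change, cut off to the region where $X$ and $X/|Y|$ are small. The displacement is $\cO(\e XR^2)$, so the bound $\mathsf k=\cO(\e R^2)$ is preserved. Now $\mathsf k$ vanishes to second order on the faces, and therefore $\mathsf k=\cos^2\sigma\,\cO(\e R^2)$. Thus
\begin{equation}\label{decay}
\g-\g_0=O(\e X^2),\qquad \F=O(\e X^2)
\end{equation}
in the static frame, with all derivatives. Both changes of coordinates commute with $\partial_t$, so $K=\partial_T+\partial_\varphi$. \qed

\subsection{The horizons: proof of Theorem~\ref{T1}(c)}
Near $p_i$, absorb $e^{c_i}$ into $w$ and use the coordinates \eqref{cone} with $z=\sigma$. By Proposition~\ref{Psol}, $e^{2u}\gamma$ and $F$ agree with their cone values up to a relative error $O(\vr^{1/2})$. The form $\omega_{q_i}$ has no $dz$-component and decays as $|z|\to\infty$. Integrating \eqref{om} therefore shows that $\omega-\omega_{q_i}$ has the same relative order. This proves the convergence of $\g$ to $\g_{q_i}$, and likewise that of $\F$. By Lemma~\ref{Lcone} and Gauss's law, $Q=\sum q_i/(1-q_i^2)$.

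Set
\[
\mathsf v=t-\frac{q^2(1+q^2)}{\lambda\vr},\qquad \tilde\xi=\xi+\frac{2q(1-q^2)}\lambda\log\vr ,
\]
where $q=q_i$. In these coordinates $\g_q$ is smooth across $\vr=0$. For $N_0=\vr\partial_\vr$, the form $\g_q(N_0,\cdot)$ is a positive multiple of $\vr\,d\mathsf v$. Let $\mathsf h=\g-\g_q$, and let $x^A$ be coordinates on the sphere. All coordinate components of $\mathsf h$ tend to zero, except possibly
\[
\mathsf h_{\vr\vr}=\vr^{-2}\mathsf h(N_0,N_0),\qquad \mathsf h_{\vr A}=\vr^{-1}\mathsf h(N_0,\partial_A).
\]

Suppose that $\mathsf h=O(\vr^{3/7})$ in the invariant coframe, and that $\mathsf h(N_0,N_0)$ and $\mathsf h(N_0,\partial_A)$ are $O(\vr^s)$ with $s\ge3/7$, $s\ne1$. Consider a $\mathsf v$-independent displacement $\tau\partial_{\mathsf v}+Z^A\partial_A$. To first order, it changes $\mathsf h(N_0,N_0)$ by a positive multiple of $\vr N_0\tau$. It changes $\mathsf h(N_0,\partial_A)$ by $(\g_q)_{AB}N_0Z^B$ plus terms involving $\vr\tau$ and its derivatives.

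Two integrations in $\vr$ thus cancel these components, with $\tau=O(\vr^{s-1})$ and $Z^A=O(\vr^s)$. The remaining errors are $O(\vr^{s+3/7})$. Starting from $s=3/7$, four steps give $s=15/7>2$. Then $\g$ extends continuously to $\vr=0$, where it equals $\g_q$, and we continue it by $\g_q$ for $\vr<0$. \qed

\subsection{Equality in the energy bound: proof of Theorem~\ref{T1}(d)}
We express the charges through the curvature, in the spirit of \cite{AM}, and then use a form of the Witten--Nester identity \cite{Ne}. Along $S_r$, take an orthonormal frame with $e_0=n$ and $e_1=\nu$. Put
\[
\mathsf R_{abcd}=R_{abcd}+\g_{ac}\g_{bd}-\g_{ad}\g_{bc}=O(X^2).
\]
For a Killing field $Z$ of $\g_0$, and with $\varepsilon^{0123}=1$, let
\[
I(Z)=\lim_{r\to\infty}\oint_{S_r}\tfrac14\varepsilon^{abcd}\,\nabla_aZ_b\,\mathsf R_{cd23}.
\]
Since $\nabla Z=O(X^{-1})$ and $|S_r|=O(X^{-2})$, errors $O(X)$ in $\nabla Z$ or $O(X^4)$ in $\mathsf R$ do not affect the limit.

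For $Z=\partial_T$ the integrand is $\sinh r\;\mathsf R_{2323}$. Herzlich's formula \cite[\S3]{He}, which holds under our decay and integrability conditions, states that
\[
8\pi E=-\lim_{r\to\infty}\oint_{S_r}\sinh r\,\big(\mathrm{Ric}_g-\tfrac12R_gg-g\big)(\nu,\nu).
\]
By the Gauss equation, $I(\partial_T)=8\pi E$.

For $Z=\partial_\varphi$, the Codazzi equation turns the integrand into $-\frac12\langle d^\nabla k(e_2,e_3),\operatorname{curl}Z\rangle$. In hyperbolic space, $\nabla_V\operatorname{curl}Z=2V\times Z$. Stokes' theorem on $S_r$ then gives
\[
I(\partial_\varphi)=\lim_{r\to\infty}\oint_{S_r} k(\partial_\varphi,\nu)=-8\pi J .
\]
Hence $I(K)=8\pi(E-J)$.

Now let $\Gamma=\Gamma_ae^a$, $\Pi=\Gamma^0\Gamma^1\Gamma^2\Gamma^3$ and $\Lambda=-\frac i4\F_{ab}\Gamma^{ab}\Gamma$. Equation \eqref{KSE} reads $\mathcal D\psi=\Lambda\psi$, where $\mathcal D=\nabla-iA+\frac12\Gamma$ has curvature $\frac14\mathsf R^{ab}\Gamma_{ab}-i\F$. Using $\overline{\Gamma_a\psi}=-\bar\psi\Gamma_a$, we obtain
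\[
d(\bar\psi\,\Pi\Lambda\psi)=\bar\psi\,\Pi\big(\tfrac14\mathsf R^{ab}\Gamma_{ab}-i\F-\Gamma\wedge\Lambda\big)\psi+\overline{\Lambda\psi}\wedge\Pi\Lambda\psi .
\]
We integrate this identity over $S_r$. Since $|\psi|^2=-\g(K,n)=O(X^{-1})$, the last term does not contribute in the limit. The Clifford relations give
\[
(\Gamma\wedge\Lambda)(e_2,e_3)=-i(\F_{23}+\Pi\F_{01}),
\]
so the terms in $\F_{23}$ cancel. Moreover, \eqref{KSE} implies $i\bar\psi\Gamma_{ab}\psi=\nabla_aK_b+O(X)$, so the curvature term tends to $-\frac i2I(K)$. As $\Pi^2=-1$ and $\bar\psi\psi=f=1+O(X)$, we conclude that
\[
I(K)=2\lim_{r\to\infty}\oint_{S_r}f\,\F_{10}=8\pi Q .
\]
Thus $E=J+Q$, and Theorem~\ref{T1} is proved. \qed

\subsection{Complete initial data: proof of Theorem~\ref{T2}}
Fix the points $w_i$ and use the disc model. Choose the cut-offs of Section~\ref{S-chart} so that the coordinates are unchanged on a ball $\{r\le r_0\}$ containing the $\mathcal U_i$ in its interior. Then $T$ is globally defined, and \eqref{decay} holds outside the $\mathcal U_i$. For small $\e$, $dT$ is timelike there.

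On the balls $\mathcal U_i$ we have $T=t$ and $|\omega_0|_\gamma=|w|\le C_0<1$, so the estimate of Section~\ref{S-time} applies. Hence $\{T=0\}$ is spacelike. By Theorem~\ref{T1}(b) and (c), it is complete and has the stated ends.

By Michel's identity \cite{Mi} and \eqref{decay}, $\Xi(Z)$ equals the flux of the mass integrand through $S_{r_0}$, up to $O(\e^2)$. This flux is linear in the perturbation of the data. Write $\g=\g_0+\dot\g+O(\e^2)$ on compact sets avoiding the $p_i$, with $\dot\g$ linear in $q$.

Since $\F=O(\e)$, the tensor $\dot\g$ solves the linearized vacuum equations. Its flux can therefore be computed on small spheres about the $p_i$. Let $d$ denote the distance to $p_i$ for $d\sigma^2+\gamma$. Differentiating \eqref{om} and \eqref{form} at $q=0$ gives $\dot b=2q_i/d+O(d^{-1/2})$, while $\dot u$, $\dot u'$ and $\dot\omega$ are $O(d^{-1/2})$. Hence
\[
\dot\g=\frac{2q_i}d\big(\g_0+2K^\flat\otimes K^\flat\big)+O(d^{-1/2}),
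\]
with the corresponding bounds on derivatives.

The leading term is the linearized Schwarzschild field of a mass $q_i$ with four-velocity $K$. As the sphere shrinks, the remainder contributes $O(d^{1/2})$, and the flux tends to the value $-q_i\g_0(Z,K)$ given by the ADM energy--momentum of this field. Summing over $i$ proves \eqref{first}. The formula for $J$ follows from $\g_0(\partial_\varphi,K)=|w|^2/(1-|w|^2)$ on the equatorial plane. \qed

\begin{thebibliography}{CCKM}
\bibitem[AM]{AM} A.~Ashtekar, A.~Magnon, \emph{Asymptotically anti-de Sitter space-times}, Class. Quantum Grav. 1 (1984), L39.
\bibitem[BS]{BS} W.~D.~Biggs, J.~E.~Santos, \emph{Charged static AdS black hole binaries}, arXiv:2407.00151.
\bibitem[CCKM]{CCKM} S.~L.~Cacciatori, M.~M.~Caldarelli, D.~Klemm, D.~S.~Mansi, \emph{More on BPS solutions of $N=2$, $D=4$ gauged supergravity}, JHEP 07 (2004), 061.
\bibitem[CL]{CL} Y.~Cai, J.~T.~Liu, \emph{Towards the construction of multi-centered black holes in AdS}, arXiv:2205.14008.
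\bibitem[CK1]{CK1} M.~M.~Caldarelli, D.~Klemm, \emph{Supersymmetry of anti-de Sitter black holes}, Nucl. Phys. B 545 (1999), 434.
\bibitem[CK2]{CK2} M.~M.~Caldarelli, D.~Klemm, \emph{All supersymmetric solutions of $N=2$, $D=4$ gauged supergravity}, JHEP 09 (2003), 019.
\bibitem[ChK]{ChK} S.~Chimento, D.~Klemm, \emph{Multi-centered black holes with a negative cosmological constant}, arXiv:1311.6937.
\bibitem[CN]{CN} P.~T.~Chru\'sciel, G.~Nagy, \emph{The mass of spacelike hypersurfaces in asymptotically anti-de Sitter space-times}, Adv. Theor. Math. Phys. 5 (2001), 697.
\bibitem[CRT]{CRT} P.~T.~Chru\'sciel, H.~S.~Reall, P.~Tod, \emph{On Israel--Wilson--Perj\'es black holes}, Class. Quantum Grav. 23 (2006), 2519.
\bibitem[FG]{FG} C.~Fefferman, C.~R.~Graham, \emph{The ambient metric}, Ann. of Math. Stud. 178, Princeton, 2012.
\bibitem[GH]{GH} G.~W.~Gibbons, C.~M.~Hull, \emph{A Bogomolny bound for general relativity and solitons in $N=2$ supergravity}, Phys. Lett. B 109 (1982), 190.
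\bibitem[GHW]{GHW} G.~W.~Gibbons, C.~M.~Hull, N.~P.~Warner, \emph{The stability of gauged supergravity}, Nucl. Phys. B 218 (1983), 173.
\bibitem[HH]{HH} J.~B.~Hartle, S.~W.~Hawking, \emph{Solutions of the Einstein--Maxwell equations with many black holes}, Comm. Math. Phys. 26 (1972), 87.
\bibitem[He]{He} M.~Herzlich, \emph{Computing asymptotic invariants with the Ricci tensor on asymptotically flat and asymptotically hyperbolic manifolds}, Ann. Henri Poincar\'e 17 (2016), 3605.
\bibitem[HZ]{HZ} S.~Hirsch, Y.~Zhang, \emph{Classification of maximally charged black holes}, arXiv:2608.24843.
\bibitem[HKS]{HKS} G.~T.~Horowitz, M.~Kolanowski, J.~E.~Santos, \emph{Almost all extremal black holes in AdS are singular}, JHEP 01 (2023), 162.
\bibitem[K+]{Kim} S.~Kim, S.~Kundu, E.~Lee, J.~Lee, S.~Minwalla, C.~Patel, \emph{`Grey Galaxies' as an endpoint of the Kerr-AdS superradiant instability}, arXiv:2305.08922.
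\bibitem[KP]{KP} V.~A.~Kosteleck\'y, M.~J.~Perry, \emph{Solitonic black holes in gauged $N=2$ supergravity}, Phys. Lett. B 371 (1996), 191.
\bibitem[Mi]{Mi} B.~Michel, \emph{Geometric invariance of mass-like asymptotic invariants}, J. Math. Phys. 52 (2011), 052504.
\bibitem[Ne]{Ne} J.~M.~Nester, \emph{A new gravitational energy expression with a simple positivity proof}, Phys. Lett. A 83 (1981), 241.
\bibitem[Ral]{Ral} V.~Rallabhandi, \emph{On energy bounds in asymptotically locally AdS spacetimes}, arXiv:2508.19108.
\bibitem[Ra1]{Ra1} S.~Raulot, \emph{Positive energy-momentum theorems for asymptotically AdS spin initial data sets with charge}, arXiv:2601.11728.
\bibitem[Ra2]{Ra2} S.~Raulot, \emph{Charged parallel spinors and applications to mass--charge inequalities}, arXiv:2607.05980.
\bibitem[WX]{WX} Y.~Wang, X.~Xu, \emph{Hyperbolic positive energy theorem with electromagnetic fields}, arXiv:1210.2017.
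\end{thebibliography}

\end{document}
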